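\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tdelta}{\tilde{\Delta}}
\newcommand{\FQSym}{\mathbf{FQSym}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ad}{\triangleright}
\newcommand{\OO}{\mathcal{O}}

\title{Free and cofree Hopf algebras without a grading}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{\indent Definition}
\newtheorem{lemma}[defi]{\indent Lemma}
\newtheorem{cor}[defi]{\indent Corollary}
\newtheorem{theo}[defi]{\indent Theorem}
\newtheorem{prop}[defi]{\indent Proposition}
\newenvironment{proof}{{\bf Proof.}}{\hfill $\Box$\medskip}

\begin{document}

\maketitle

ABSTRACT. Let $H$ be a connected Hopf algebra over a field of characteristic zero, whose underlying algebra is free.
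No grading is given, and no relation between the free generators and the coproduct is assumed.
We prove that $H$ has a system of free generators on which the coproduct is triangular.
This yields an intrinsic description of the Malvenuto-Reutenauer Hopf algebra $\FQSym$: it is the only cofree Hopf algebra of countable dimension
which is freely generated by a set containing infinitely many primitive elements.
Moreover, a connected Hopf algebra of countable dimension is free, cofree, or both, exactly when it is respectively a Hopf subalgebra,
a quotient, or a retract of $\FQSym$.\\

KEYWORDS. Free and cofree Hopf algebras; connected Hopf algebras; Malvenuto-Reutenauer Hopf algebra; valuations.\\

AMS CLASSIFICATION. 16T05, 16T30, 16S10, 17B01.

\tableofcontents

\section*{Introduction}

Many Hopf algebras coming from combinatorics are free as algebras and cofree as coalgebras. The best known are the Hopf algebra of permutations
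$\FQSym$ \cite{AS,MR,PR} and the Hopf algebra of planar binary trees \cite{LR}. Foissy \cite{Foissy} studied such objects when they are positively graded,
with finite-dimensional components. He showed that they are self-dual and determined by the dimensions of their components.
In characteristic zero, he also obtained the freeness of their Lie algebras of primitive elements, and found that the standard examples
other than $K[X]$ all become isomorphic when the gradings are forgotten. Recently, Yu and Zhou \cite{YZ} proved that the coideal subalgebras
of a free, positively graded Hopf algebra are free, and that the quotients of a cofree one are cofree.

So the standard examples are different gradings of a single Hopf algebra. This suggests three questions, in which no grading appears:
\begin{enumerate}
\item Which properties characterize this Hopf algebra?
\item What are its Hopf subalgebras, its quotients and its retracts?
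\item What are the connected coproducts on a free algebra? Are their Lie algebras of primitive elements always free?
\end{enumerate}
The graded theory works by induction on the degree: the reduced coproduct of a homogeneous generator involves only generators of smaller degree.
Without a grading, this induction has no starting point. Free algebras have wild automorphisms \cite{Umirbaev}, so one cannot expect
to improve the given generators by elementary transformations either. For a cocommutative coproduct, question 3 already contains a problem
usually attributed to Cohn: is a Lie algebra free when its enveloping algebra is free? This is a case of Bourbaki's question on Lie algebras
of cohomological dimension one, whose history is described in \cite{Zus}. The answer is negative in characteristic $p>2$ \cite{ZMU}.

We answer the three questions over any field of characteristic zero. The central result (theorem \ref{main}) is the following.
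\begin{quote}
{\it A connected Hopf algebra which is free as an algebra has a well-ordered system of free generators $(z_i)$ such that
$\Delta(z_i)-z_i\otimes 1-1\otimes z_i$ involves only the $z_j$ with $j<i$.}
\end{quote}
There is no finiteness assumption. It follows that its primitive elements form a free Lie algebra and that its coideal subalgebras
are free (corollary \ref{lie}). We then prove that a Hopf algebra of countable dimension is isomorphic to $\FQSym$ if, and only if, it is cofree and
one of its free generating sets contains infinitely many primitive elements (theorem \ref{unique}).
Finally, for a connected Hopf algebra $H$ of countable dimension (theorem \ref{sub}):
\begin{eqnarray*}
H\mbox{ is free}&\Longleftrightarrow&H\mbox{ is a Hopf subalgebra of }\FQSym,\\
H\mbox{ is cofree}&\Longleftrightarrow&H\mbox{ is a quotient of }\FQSym,\\
H\mbox{ is free and cofree}&\Longleftrightarrow&H\mbox{ is a retract of }\FQSym.
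\end{eqnarray*}
The implications from right to left are those of \cite{YZ}; the converses are proved here. We do not treat positive characteristic,
and we do not classify the retracts of $\FQSym$ up to isomorphism.

Here is the method. If $H$ is freely generated by $X$, the substitution $x\mapsto x+t_x$, where the $t_x$ are new variables,
deforms the identity of $H$ as an algebra morphism, but it ignores the coproduct. In section 2, we construct a valuation compatible with both
the coproduct and the adjoint action. Taking leading terms, we turn the substitution into a non-trivial deformation which is a Hopf algebra morphism.
In section 3, the degree in the $t_x$ is used to split off a free factor, and an induction gives the triangular generators.
Section 4 is a back-and-forth argument in the manner of Fra\"\i ss\'e.

Several ideas are borrowed. Greatest words in shuffle products were used by Radford \cite{Radford2}. The passage to leading terms is modelled on
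Borel's fixed point theorem and on the rescaling of polynomial maps in the theory of unipotent flows.
The plan of section 3, a splitting in the finitely generated case followed by a study of the augmentation ideal, is that of the
theorem of Stallings and Swan on free groups \cite{Stallings,Swan}. No result of \cite{Foissy} is used in the proofs.\\

{\bf Notations.}
\begin{enumerate}
\item The base field $K$ has characteristic zero. Finite sets are countable. The free product of algebras is denoted by $*$.
\item For a Hopf algebra $H$, we write $\Delta(a)=a_{(1)}\otimes a_{(2)}$ and $a\ad y=a_{(1)}yS(a_{(2)})$. We put $H^+=Ker(\varepsilon)$,
$Q(H)=H^+/H^{+2}$, and $\tdelta(a)=\Delta(a)-a\otimes 1-1\otimes a$ for $a\in H^+$.
\item $H$ is {\it connected} if each element of $H^+$ is killed by an iterate of $\tdelta$. It is {\it free} if it is a free algebra
$K\langle X\rangle$; subtracting scalars, we always take $X\subseteq H^+$. It is {\it cofree} if it is isomorphic to a tensor coalgebra
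with the deconcatenation coproduct; it is then connected. It is {\it finitely generated} if it is so as an algebra.
\item Gradings and filtrations are indexed by $\mathbb{N}$; filtrations are increasing and exhaustive.
A graded Hopf algebra is {\it positively graded} if its component of degree $0$ is $K$.
\end{enumerate}

\section{Triangular Hopf algebras}

\subsection{Preliminary results}

We use the following standard facts \cite{Montgomery}. A connected bialgebra is a Hopf algebra with bijective antipode.
A bialgebra generated by a connected subcoalgebra containing $1$ is connected. Each finite subset of a coalgebra lies in a finite-dimensional subcoalgebra,
so a connected Hopf algebra is the directed union of its finitely generated Hopf subalgebras.
We also use Radford's theorem \cite{Radford1}: {\it a pointed Hopf algebra, in particular a connected one, is a free left and right module
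over each of its Hopf subalgebras.} So, if $A$ is a Hopf subalgebra of a connected $H$, then $H\otimes_A A^+=HA^+$.

\begin{lemma}\label{basic}
Let $H=K\langle X\rangle$ be a connected Hopf algebra.
\begin{enumerate}
\item $H^+$ is a free left $H$-module with basis $X$, and $\bigcap_n (H^+)^n=(0)$.
\item A family of elements of $H^+$ which is linearly independent in $Q(H)$ freely generates a subalgebra.
\item If $A\subseteq A'\subseteq A''$ are Hopf subalgebras of $H$ and $A''A^+=A''A'^+$, then $A=A'$.
\end{enumerate}
\end{lemma}

\begin{proof} The first point is clear. The second is seen on the terms of lowest length in a relation.
For the third, $A''\otimes_{A'}(A'^+/A'A^+)=(0)$, so $A'^+=A'A^+$ and $A'\otimes_A K=K$. Thus the free right $A$-module $A'$ has rank one:
$A'=uA$. As $1\in uA$, the element $u$ of $K\langle X\rangle$ is a scalar. \end{proof}

A {\it cocycle} of $H$ is an element $c\in H^+\otimes H^+$ such that $(\tdelta\otimes \Id)(c)=(\Id\otimes \tdelta)(c)$.
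The next criterion is well known.

\begin{lemma}\label{cofree}
A connected Hopf algebra $H$ is cofree if, and only if, each of its cocycles has the form $\tdelta(w)$, with $w\in H^+$.
\end{lemma}

\begin{proof} $\Longrightarrow$. Let $H$ be the tensor coalgebra on $V$, and let $c$ be a cocycle. Let $w$ be the concatenation of
the component of $c$ in $V\otimes H^+$. The cocycle $c-\tdelta(w)$ has no component in $V\otimes H^+$.
Projecting its cocycle identity onto $V\otimes H^+\otimes H^+$ shows that it is zero.

$\Longleftarrow$. A projection of $H^+$ onto the space $\g$ of primitive elements embeds the coalgebra $H$ in the tensor coalgebra on $\g$.
Assume that $H$ contains all the words of length $<n$, and let $u$ be a word of length $n$. Then $\tdelta(u)$ is a cocycle of $H$,
equal to some $\tdelta(w)$. So $u-w\in \g$ and $u\in H$. \end{proof}

\subsection{Factors}

\begin{defi}\textnormal{
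Let $A$ be a Hopf subalgebra of a connected Hopf algebra $H$. A {\it triangular system} of $H$ over $A$ is a well-ordered family $(z_i)_{i\in I}$
in $H^+$ such that:
\begin{enumerate}
\item $H=A*K\langle z_i,\ i\in I\rangle$.
\item $\tdelta(z_i)\in H_{<i}\otimes H_{<i}$ for all $i$, where $H_{<i}$ is the subalgebra generated by $A$ and the $z_j$, $j<i$.
\end{enumerate}
If such a system exists, $A$ is a {\it factor} of $H$. We say that $H$ is {\it triangular} if $K$ is a factor of $H$.
}\end{defi}

In this situation:
\begin{equation}\label{E1}
H^+=HA^+\oplus \bigoplus_{i\in I} Hz_i,\hspace{1cm} Q(H)=Q(A)\oplus \bigoplus_{i\in I} K\overline{z_i},
\end{equation}
each $Hz_i$ being free of rank one. Triangular systems can be concatenated. So a factor of a factor is a factor. More generally, if each term of a
well-ordered chain is a factor of the next one, and if the terms at limit ordinals are unions, then the first term is a factor of the union of the chain.

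If $c$ is a cocycle of a connected Hopf algebra $A$, we denote by $A[c]$ the algebra $A*K[z]$, with $\tdelta(z)=c$.
It is a connected Hopf algebra, and $A$ is a factor of it.

\begin{lemma}\label{extend}
Let $A$ be a factor of $H$ and let $H'$ be cofree. Any Hopf algebra morphism $f:A\longrightarrow H'$ extends to $H$.
\end{lemma}

\begin{proof} If $f$ is defined on $H_{<i}$, then $(f\otimes f)\circ\tdelta(z_i)$ is a cocycle of $H'$. By lemma \ref{cofree}, it is
some $\tdelta(w)$, and we put $f(z_i)=w$. \end{proof}

\begin{lemma}\label{weights}
A triangular Hopf algebra $A$ has a Hopf algebra filtration such that $F_0A=K$ and $\gr A$ is freely generated by homogeneous primitive elements.
\end{lemma}

\begin{proof} By transfinite induction, give $z_i$ a positive integer weight, greater than the total weight of each of the
tensors of monomials occurring in $\tdelta(z_i)$. Then filter $A$ by the weight. \end{proof}

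\subsection{Yetter-Drinfeld modules}

A Yetter-Drinfeld module over $A$ is a left module $N$ with a left coaction $\lambda(n)=n_{(-1)}\otimes n_{(0)}$, such that
$\lambda(a\cdot n)=a_{(1)}n_{(-1)}S(a_{(3)})\otimes a_{(2)}\cdot n_{(0)}$.

\begin{lemma}\label{YD}
Let $A$ be triangular, and let $N$ be a Yetter-Drinfeld module which is projective as an $A$-module. Then $N$ is a free module, with a
well-ordered basis $(n_j)$ such that:
$$\lambda(n_j)-1\otimes n_j\in A^+\otimes \sum_{i<j}A\cdot n_i.$$
\end{lemma}

\begin{proof} Embed $N$ in a free module $A\otimes W$. Then $\lambda$ gives an injective morphism of modules
$\iota:N\longrightarrow L=A\otimes A\otimes W$, where:
$$a\cdot(h\otimes b\otimes w)=a_{(1)}hS(a_{(3)})\otimes a_{(2)}b\otimes w.$$
Filter $A$ as in lemma \ref{weights}, $L$ by the total weight of its first two factors, and $N$ through $\iota$.
The action of $\gr A$ on $\gr L$ is given by the same formula. For a homogeneous $a$, the element $a\cdot(h\otimes 1\otimes w)$ is
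$h\otimes a\otimes w$ plus terms whose second factor has smaller degree. So $\gr L$ is the free module on $\gr A\otimes 1\otimes W$.

A submodule of a free module over a free algebra is projective \cite{Cohn}, and a graded projective module over $\gr A$ has a homogeneous basis.
So $\gr N$ has a homogeneous basis. Lift it to a basis $(n_j)$ of $N$, well-ordered so that the degrees do not decrease.

If $h\in F_eA$, then $\Delta(h)-1\otimes h\in A^+\otimes F_{e-1}A$. As $(\Id\otimes \iota)\circ\lambda=(\Delta\otimes \Id\otimes \Id)\circ\iota$,
we get $\lambda(n)-1\otimes n\in A^+\otimes F_{d-1}N$ for all $n\in F_dN$. Finally, $F_{d-1}N$ lies in the submodule generated by the
$n_i$ of degree $<d$. \end{proof}

\section{From algebra morphisms to Hopf algebra morphisms}

\subsection{A valuation on a free, connected Hopf algebra}

Let $E=K\langle X\rangle$ be a connected Hopf algebra. Choose a total order on the non-empty monomials in $X$ for which
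{\it a shorter monomial is greater than a longer one}. Let $\Gamma$ be the set of finite sequences of non-empty monomials.
We order $\Gamma$ lexicographically, a proper prefix of a sequence being smaller than this sequence.
For $u,w\in \Gamma$, let $u+w$ be the greatest shuffle of $u$ and $w$.

\begin{lemma}\label{monoid}
If $u<u'$, then $u+w<u'+w$. Moreover, $(\Gamma,+)$ is a commutative monoid, which embeds in a totally ordered $\mathbb{Q}$-vector space
$\Gamma_\mathbb{Q}$.
\end{lemma}

\begin{proof} If $u$ is a proper prefix of $u'$, append the rest of $u'$ to $u+w$. Otherwise, let $i$ be the first position where $u$ and $u'$ differ.
Keep the part of the shuffle $u+w$ which precedes the $i$-th term of $u$, continue with the $i$-th term of $u'$, and complete arbitrarily to a shuffle
of $u'$ and $w$. In both cases, we obtain a shuffle of $u'$ and $w$ greater than $u+w$.

Hence $(u+u')+u''$ and $u+(u'+u'')$ are both the greatest shuffle of the three sequences. So $\Gamma$ is a totally ordered, cancellative,
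commutative monoid, whose zero is the empty sequence. Its group of differences is totally ordered, hence torsion-free, and we tensor it with $\mathbb{Q}$. \end{proof}

For $y\in E$ and $w=(m_1,\ldots,m_n)\in\Gamma$, let $\langle y,w\rangle$ be the coefficient of $m_n\otimes \ldots\otimes m_1$ in the iterated coproduct
$\Delta^{(n-1)}(y)$; note the reversed order. If $w$ is empty, we put $\langle y,w\rangle=\varepsilon(y)$. As $E$ is connected, only finitely many
of these coefficients are non-zero. For $y\neq 0$, we put:
$$v(y)=\max\{w\in \Gamma\mid \langle y,w\rangle\neq 0\},$$
and $v(0)=-\infty$. For $\gamma\in\Gamma_\mathbb{Q}$, the conditions $v\leq \gamma$ and $v<\gamma$ define subspaces $E_{\leq\gamma}$ and $E_{<\gamma}$.
The quotient $E_{\leq\gamma}/E_{<\gamma}$ has dimension at most $1$.

\begin{prop}\label{val}
For all non-zero $y,z\in E$ and all $b\in E$:
\begin{enumerate}
\item $v(yz)=v(y)+v(z)$ and $v(yz-zy)<v(yz)$.
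\item $\Delta(y)-1\otimes y\in E\otimes E_{<v(y)}$.
\item $b\ad y-\varepsilon(b)y\in E_{<v(y)}$.
\end{enumerate}
\end{prop}

\begin{proof} 1. The iterated coproducts are multiplicative, and the coefficient of the empty monomial is $\varepsilon$. Therefore:
$$\langle yz,w\rangle=\sum_{u,u'}N_{u,u'}^w\langle y,u\rangle\langle z,u'\rangle.$$
Here $N_{u,u'}^w$ counts the quasi-shuffles \cite{Hoffman} of $u$ and $u'$ equal to $w$: one shuffles $u$ and $u'$, and replaces some pairs
$m,m'$ of consecutive terms, with $m$ from $u$ and $m'$ from $u'$, by the monomial $mm'$. As $mm'<m$, such replacements strictly decrease the sequence.
By lemma \ref{monoid}, $\langle yz,w\rangle=0$ if $w>v(y)+v(z)$. For $w=v(y)+v(z)$, we find $N\langle y,v(y)\rangle\langle z,v(z)\rangle$,
where $N\geq 1$ is the number of shuffles of $v(y)$ and $v(z)$ equal to $w$. This is symmetric in $y,z$, and non-zero since the characteristic is zero.\\

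2. Write $\Delta(y)=1\otimes y+\sum_m m\otimes y_m$, where $m$ runs over the non-empty monomials. Then $\langle y_m,w\rangle=\langle y,(w,m)\rangle$.
So, if $y_m\neq 0$, then $v(y_m)<(v(y_m),m)\leq v(y)$.\\

3. We can assume that $\varepsilon(b)=0$. We prove, by induction on the length of $w$ and for all $y$ at once, that
$\langle b\ad y,w\rangle\neq 0$ implies $w<v(y)$. The empty sequence does not occur, as $\varepsilon(b\ad y)=0$.
Write $\Delta(y)=y\otimes 1+\sum_m y^m\otimes m$, so that $\langle y^m,w'\rangle=\langle y,(m,w')\rangle$. Since
$\Delta(b\ad y)=b_{(1)}y_{(1)}S(b_{(3)})\otimes b_{(2)}\ad y_{(2)}$, we have:
\begin{eqnarray*}
\Delta(b\ad y)&=&(b\ad y)\otimes 1+\sum_m (b\ad y^m)\otimes m\\
&&+\sum_m b_{(1)}y^mS(b_{(3)})\otimes \left(b_{(2)}\ad m-\varepsilon(b_{(2)})m\right).
\end{eqnarray*}
For any $c\in E$, the tensor $c_{(1)}\otimes S(c_{(2)})-\varepsilon(c)1\otimes 1$ lies in $E^+\otimes E+E\otimes E^+$.
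So $c\ad m-\varepsilon(c)m$ is a combination of monomials longer than $m$, hence smaller than $m$.

Let $w=(m',w')$ satisfy $\langle b\ad y,w\rangle\neq 0$. One of the two sums contributes to this coefficient. If the first one does, then
$\langle b\ad y^{m'},w'\rangle\neq 0$. By induction $w'<v(y^{m'})$, so $w<(m',v(y^{m'}))\leq v(y)$.
If the second one does, then $m'<m$ for some $m$ with $y^m\neq 0$, so $w<(m)\leq v(y)$. \end{proof}

\subsection{Degeneration of an algebra morphism}

If $B$ is a graded Hopf algebra, the projection $p:B\longrightarrow B_0$ is a Hopf algebra morphism.
For a map $\phi$ with values in $B$, we denote by $\phi_r$ its component in $B_r$.

\begin{prop}\label{degen}
Let $\pi:B\longrightarrow E$ be a morphism of graded Hopf algebras, with $E$ free and connected. Let $A$ be a finitely generated Hopf algebra and
let $\phi:A\longrightarrow B$ be an algebra morphism. We assume that $\phi_0$ is a Hopf algebra morphism, that $\phi\neq\phi_0$, and that:
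\begin{equation}\label{hyp}
(p\otimes \pi)\circ\Delta\circ\phi=(\phi_0\otimes \pi\phi)\circ\Delta.
\end{equation}
Then there exists an algebra morphism $\psi:A\longrightarrow B$ such that:
\begin{enumerate}
\item $\psi_0=\phi_0$ and $\psi\neq\psi_0$.
\item $(\Id\otimes \pi)\circ\Delta\circ\psi=(\psi\otimes \pi\psi)\circ\Delta$.
\item $\psi=\phi_0$ on each Hopf subalgebra of $A$ on which $\phi=\phi_0$.
\end{enumerate}
\end{prop}

\begin{proof} {\it First step: three identities.} Let $\tau$ be a central indeterminate; all the maps are extended $K[\tau]$-linearly. We put:
$$\widehat{\phi}=\sum_r\phi_r\tau^r,\hspace{.7cm}\theta=\pi\circ\widehat{\phi},\hspace{.7cm}\delta=(\Id\otimes\pi)\circ\Delta.$$
These are algebra morphisms, so $\theta S$ is the convolution inverse of $\theta$. We define $\Phi:A\longrightarrow B\otimes E[\tau]$ by:
$$\Phi(a)=\delta\widehat{\phi}(a_{(1)})\,\big(1\otimes \theta S(a_{(2)})\big),$$
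and we write $\Phi(a)=\Phi'(a)\otimes\Phi''(a)$, the sum being understood. The coefficient of $\tau^0$ in $\Phi(a)$ is $\phi_0(a)\otimes 1$,
and $(\Id\otimes\varepsilon)\circ\Phi=\widehat{\phi}$. Separating the total degrees in (\ref{hyp}), we see that it also holds for $\widehat\phi$. Hence:
\begin{equation}\label{I0}
(p\otimes \Id)\Phi(a)=\phi_0(a)\otimes 1,\hspace{.5cm}\mbox{and so}\hspace{.5cm}\varepsilon(\Phi'(a))\Phi''(a)=\varepsilon(a)1.
\end{equation}
For $y\in E[\tau]$, let $T_a(y)=\theta(a_{(1)})\,y\,\theta S(a_{(2)})$. Then:
\begin{eqnarray}
T_a(y)&=&\big(\pi\Phi'(a)\ad y\big)\,\Phi''(a),\label{I1}\\
\Phi(ab)&=&\Phi(a_{(1)})\,(\Id\otimes T_{a_{(2)}})\Phi(b),\label{I2}\\
(\delta\otimes\Id)\Phi(a)&=&(\Id\otimes\Delta)\Phi(a_{(1)})\,\big(1\otimes(\pi\otimes\Id)\Phi(a_{(2)})\big).\label{I3}
\end{eqnarray}
Indeed, $(\pi\otimes\Id)\Phi(a)=\Delta\theta(a_{(1)})(1\otimes\theta S(a_{(2)}))$. With $ey=(e_{(1)}\ad y)e_{(2)}$, this gives (\ref{I1}).
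Next, $\Phi(ab)=\delta\widehat\phi(a_{(1)})\Phi(b)(1\otimes\theta S(a_{(2)}))$ and $\delta\widehat\phi(a)=\Phi(a_{(1)})(1\otimes\theta(a_{(2)}))$,
which gives (\ref{I2}). The right-hand side of (\ref{I3}) is:
$$(\Id\otimes\Delta)\delta\widehat\phi(a_{(1)})\,\big(1\otimes\Delta\theta(S(a_{(2)})a_{(3)})\big)\,\big(1\otimes 1\otimes\theta S(a_{(4)})\big).$$
The middle factor cancels and $(\Id\otimes\Delta)\circ\delta=(\delta\otimes\Id)\circ\delta$, so this is the left-hand side.\\

{\it Second step: choice of a slope.} Let $C$ be a finite-dimensional subcoalgebra generating $A$. Let $W_r$ be the smallest subspaces of $E$ such that
$\Phi(C)\subseteq\sum_r B\otimes W_r\tau^r$. They are finite-dimensional, almost all zero, and $W_0\subseteq K$. As $\phi\neq\phi_0$, some $W_r$ with $r\geq 1$
is non-zero. The valuation of proposition \ref{val} takes finitely many values on each $W_r$, so we can put:
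$$\mu=\max\left\{\frac{v(y)}{r}\ \Big|\ r\geq 1,\ y\in W_r,\ y\neq 0\right\}\in\Gamma_\mathbb{Q},$$
$$\OO=\bigoplus_{r\geq 0}E_{\leq r\mu}\tau^r,\hspace{1cm}\mathfrak{p}=\bigoplus_{r\geq 0}E_{<r\mu}\tau^r.$$
By proposition \ref{val}, $\OO$ is a subalgebra of $E[\tau]$, $\mathfrak{p}$ is an ideal of $\OO$, and for $y\in\OO$ and $e\in E$:
\begin{equation}\label{I4}
\Delta(y)-1\otimes y\in E\otimes\mathfrak{p},\hspace{1cm}e\ad y-\varepsilon(e)y\in\mathfrak{p}.
\end{equation}
By the choice of $\mu$, $\Phi(C)\subseteq B\otimes\OO$. By (\ref{I1}) and (\ref{I4}), $T_c(\OO)\subseteq\OO$ for all $c\in C$.
Using (\ref{I2}) and an induction on the length of a product of elements of $C$, we get $\Phi(A)\subseteq B\otimes\OO$.\\

{\it Third step: specialization.} By proposition \ref{val}, $\OO/\mathfrak{p}$ is a commutative graded domain, whose components have dimension at most $1$.
It is not $K$. Inverting its non-zero homogeneous elements gives a ring $K[s,s^{-1}]$, with $s$ of positive degree. So $\OO/\mathfrak{p}\subseteq K[s]$.

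The image of $\Phi(a)$ in $B[s]$ has constant term $\phi_0(a)$. As the maximum $\mu$ is attained, this polynomial is not constant for some $a\in C$.
As $K$ is infinite, its value at some $s_0\in K$ is different from $\phi_0(a)$. Let $\chi:\OO\longrightarrow K$ be the character given by $s=s_0$,
and put:
$$\psi=(\Id\otimes\chi)\circ\Phi.$$
Then $\psi\neq\phi_0$, and $\psi_0=\phi_0$ by (\ref{I0}). For $y\in\OO$, formulas (\ref{I1}), (\ref{I4}) and (\ref{I0}) give:
$$\chi(T_a(y))=\varepsilon(\Phi'(a))\,\chi(y)\,\chi(\Phi''(a))=\varepsilon(a)\chi(y).$$
So, by (\ref{I2}), $\psi$ is an algebra morphism. By (\ref{I4}), $(\Id\otimes\chi)\Delta(y)=\chi(y)1$ for $y\in\OO$.
Applying $\chi$ to the last factor of (\ref{I3}), we obtain:
$$\delta\psi(a)=(\psi(a_{(1)})\otimes 1)(1\otimes\pi\psi(a_{(2)})),$$
which is the second point. Finally, on a Hopf subalgebra where $\phi=\phi_0$, we have $\Phi(a)=\phi_0(a)\otimes 1$. This gives the third point. \end{proof}

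{\bf Remark.} If all the Hopf algebras are commutative and $\pi=\Id$, then $\phi$ comes from a polynomial map $f$ between groups, and $\Phi$ from the map
$(g,\zeta)\mapsto f(g\zeta)f(\zeta)^{-1}$. The morphism $\psi$ is a rescaled limit of this map, as $\zeta$ tends to infinity.
In general, the coordinates of $\zeta$ do not commute, and the operators $T_a$ appear in (\ref{I2}).
The third point of proposition \ref{val} makes them trivial in the limit.\\

Let $H=K\langle X\rangle$ be a connected Hopf algebra. For $Y\subseteq X$, we denote by $H_Y$ the sum of all the subcoalgebras of $H$
contained in $K\langle Y\rangle$. It is a Hopf subalgebra, and $H_\emptyset=K$.

\begin{cor}\label{deform}
Let $Y\subseteq X$, and let $A$ be a finitely generated Hopf subalgebra of $H$, not contained in $K\langle Y\rangle$.
Let $B=H*K\langle t_x,\ x\in X\setminus Y\rangle$, where $H$ has degree $0$ and the $t_x$ are primitive of degree $1$.
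There exists a Hopf algebra morphism $\psi:A\longrightarrow B$ such that $\psi_0$ is the inclusion of $A$ in $H$, $\psi\neq\psi_0$,
and $\psi=\psi_0$ on $A\cap H_Y$.
\end{cor}

\begin{proof} Consider the algebra morphism from $H$ to $B$ which fixes $Y$ and sends $x$ to $x+t_x$ for $x\notin Y$. Substituting $-x$ for $t_x$,
we see that it fixes only the elements of $K\langle Y\rangle$. So its restriction $\phi$ to $A$ is different from the inclusion $\phi_0$,
and agrees with it on $A\cap H_Y$.

We apply proposition \ref{degen} to $\phi:A^{cop}\longrightarrow B^{cop}$, with $E=H^{cop}$ and $\pi=p$. Condition (\ref{hyp}) holds,
as both sides are the coproduct of $A^{cop}$. In terms of the original coproducts, we obtain an algebra morphism $\phi'$ such that:
$$(p\otimes\Id)\circ\Delta\circ\phi'=(\phi_0\otimes\phi')\circ\Delta.$$
This is condition (\ref{hyp}) for $\phi'$, with $E=B$ and $\pi=\Id$. As $B$ is free and connected, a second application of the proposition
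gives $\psi$. \end{proof}

\section{Free, connected Hopf algebras are triangular}

In this section, $H=K\langle X\rangle$ is a connected Hopf algebra.

\subsection{Finitely generated Hopf subalgebras}

\begin{lemma}\label{split}
With the notations of corollary \ref{deform}, let $D=\psi^{-1}(B_0)$.
\begin{enumerate}
\item $D$ is a finitely generated Hopf subalgebra of $A$, and $\dim Q(D)<\dim Q(A)$.
\item If $D$ is triangular, it is a factor of $A$.
\end{enumerate}
\end{lemma}

\begin{proof} 1. As $\psi$ is an injective Hopf algebra morphism, $F_rA=\psi^{-1}(B_0\oplus\ldots\oplus B_r)$ is a Hopf algebra filtration,
and $G=\gr A$ is a graded Hopf subalgebra of $B$. We have $G_0=D\neq A$. By Radford's theorem and lemma \ref{basic}, $B$ and $B^+$ are free left $G$-modules.
Applying Schanuel's lemma to $B/B^+=K=G/G^+$, we deduce that $G^+$ is a projective left $G$-module.

Let $I=\bigoplus_{r\geq 1}G_r$ and $M=I/I^2$. Then $P=G^+/IG^+$ is a graded projective $D$-module, and:
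$$P=D^+\oplus N,\hspace{1cm}N=M/MD^+=\bigoplus_{r\geq 1}N_r.$$
For each $r\geq 1$, choose a $D$-linear section $\sigma$ of the surjection $F_rA\cap A^+\longrightarrow N_r$. With the inclusion of $D^+$,
these sections define a filtered morphism of $A$-modules $A\otimes_DP\longrightarrow A^+$. As the components of $P$ are flat, its associated graded map
is a morphism $G\otimes_DP\longrightarrow G^+$, which is the identity of $P$ modulo $I$.
This morphism is surjective by induction on the degree. It splits, as $G^+$ is projective. So its kernel $L$ satisfies $L=IL$, and is zero since it is graded.
Therefore $A\otimes_DP\longrightarrow A^+$ is bijective, for any choice of $\sigma$:
\begin{equation}\label{E2}
A^+=AD^+\oplus(A\otimes_DN).
\end{equation}

The $A$-module $A^+$ is finitely generated, so $AD^+$ is too. Hence $AD^+=AD'^+$ for a finitely generated Hopf subalgebra $D'$ of $D$,
and $D=D'$ by lemma \ref{basic}. The same lemma gives $N\neq(0)$, since $D\neq A$. As $N$ embeds in a free $D$-module and $\bigcap_n(D^+)^n=(0)$,
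we have $N\neq D^+N$. By (\ref{E2}), $Q(A)=Q(D)\oplus N/D^+N$, so $\dim Q(D)<\dim Q(A)$.\\

2. The product of $G$ and the coactions $(p\otimes\Id)\circ\Delta$ and $(\Id\otimes p)\circ\Delta$ make $M$ a Hopf bimodule over $D$.
Let $M^{co}$ be its space of right coinvariants. By the fundamental theorem on Hopf modules \cite{Montgomery}, $M=M^{co}D$ and the projection
$M^{co}\longrightarrow N$ is bijective. Moreover, $M^{co}$ is a Yetter-Drinfeld module for the action $\ad$ and the left coaction $\lambda$
\cite{Schauenburg}, and this bijection is $D$-linear.

We apply lemma \ref{YD} to each $M^{co}_r$, and we order the union $(n_j)$ of the resulting bases by increasing $r$.
If $n_j\in M_r$, we choose $z_j\in F_rA\cap A^+$ with class $n_j$. We can take $\sigma(n_j)=z_j$ in (\ref{E2}).
Let $Z\subseteq D^+$ be a free generating set of $D$. Then $Z\cup\{z_j\}$ is a basis of the left $A$-module $A^+$.

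Let $A_{[r]}$ be the subalgebra generated by $D$ and the $z_j$ of degree $\leq r$. As $M_r$ is spanned by the $Dn_jD$, with $n_j$ of degree $r$,
an induction gives $F_rA\subseteq A_{[r]}$. So $Z\cup\{z_j\}$ generates the algebra $A$. It does so freely: in a relation $\alpha+\sum_z f_zz=0$,
the counit gives $\alpha=0$, then linear independence gives $f_z=0$ in $A$ for each generator $z$, and we conclude by induction on the length.
Hence $A=D*K\langle z_j\rangle$.

Let $z_j$ have degree $r$. Then $\Delta(z_j)\in\sum_k F_kA\otimes F_{r-k}A$. Modulo $A_{[r-1]}\otimes A_{[r-1]}$, an element of this sum is determined by
its image in $(M_r\otimes D)\oplus(D\otimes M_r)$. The image of $\Delta(z_j)$ is $n_j\otimes 1+\lambda(n_j)$. So the image of $\tdelta(z_j)$ is
$\lambda(n_j)-1\otimes n_j$, which lifts to $D\otimes\sum_i Dz_iD$, where $i<j$ and $z_i$ has degree $r$. Thus $(z_j)$ is a triangular system over $D$. \end{proof}

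\begin{prop}\label{fg}
Let $A$ be a finitely generated Hopf subalgebra of $H$. For any $Y\subseteq X$, $A\cap H_Y$ is a factor of $A$. In particular, $A$ is triangular.
\end{prop}

\begin{proof} We use induction on $\dim Q(A)$, for all $Y$ at once. If $A\subseteq K\langle Y\rangle$, then $A\cap H_Y=A$. Otherwise, let $D$
be as in lemma \ref{split}. It contains $A\cap H_Y$, so $D\cap H_Y=A\cap H_Y$. By the induction hypothesis for the empty set, $D$ is triangular,
so it is a factor of $A$. By the induction hypothesis for $Y$, $A\cap H_Y$ is a factor of $D$. \end{proof}

\subsection{The general case}

A subset $Y$ of $X$ is {\it closed} if $K\langle Y\rangle$ is a subcoalgebra, that is to say if $H_Y=K\langle Y\rangle$.

\begin{lemma}\label{step}
Let $Y_0\subseteq Y\subseteq Y'\subseteq X$, with $Y_0$ closed and $Y'\setminus Y_0$ finite. If $H_Y$ is free, then it is a factor of $H_{Y'}$,
which is therefore free.
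\end{lemma}

\begin{proof} Let $V\subseteq X$. We apply proposition \ref{fg} and (\ref{E1}), and pass to the direct limit over the finitely generated
Hopf subalgebras $A$ of $H$. We find that $Q(H_V)\longrightarrow Q(H)$ is injective, and that $H^+/HH_V^+$ is a flat $H$-module,
as the direct limit of the free modules $HA^+/H(A\cap H_V)^+$.\\

{\it First step.} Let $n=Card(Y'\setminus Y_0)$. As $K\langle Y_0\rangle\subseteq H_{Y'}\subseteq K\langle Y'\rangle$, we can write:
$$HH_{Y'}^+=\bigoplus_{x\in Y_0}Hx\ \oplus J,\hspace{1cm}J\subseteq\bigoplus_{x\in Y'\setminus Y_0}Hx=H^n.$$
The module $H^n/J$ is a direct summand of $H^+/HH_{Y'}^+$, so it is flat. Hence $J/H^+J$ embeds in $K^n$, and
$J=Hj_1+\ldots+Hj_k+H^+J$ for some $j_1,\ldots,j_k\in J$. By flatness again, there is an $H$-linear map $u:H^n\longrightarrow J$ fixing
$j_1,\ldots,j_k$ \cite[Theorem 4.23]{Lam}. Then $(u-\Id)(J)=H^+(u-\Id)(J)$, and this is zero by lemma \ref{basic}.
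So $J=u(H^n)$ is finitely generated. By the third point of lemma \ref{basic}, $H_{Y'}$ is generated by $K\langle Y_0\rangle$
and a finitely generated Hopf subalgebra.\\

{\it Second step.} Among the finitely generated Hopf subalgebras $A$ which generate $H_{Y'}$ together with $H_Y$, choose one for which
$m(A)=\dim\big(Q(A)/Q(A\cap H_Y)\big)$ is minimal. Let $z_1,\ldots,z_m$ be a triangular system of $A$ over $A\cap H_Y$; here $m=m(A)$.

Assume that a non-trivial linear combination $z$ of the $z_i$ lies in $H_Y^++H^{+2}$. As $Q(H_{Y'})$ embeds in $Q(H)$, it lies in $H_Y^++H_{Y'}^{+2}$.
So $z\in(A'\cap H_Y)^++A'^{+2}$, for some $A'$ generated by $A$ and a finitely generated Hopf subalgebra of $H_Y$.
As $A'$ is generated by $A'\cap H_Y$ and the $z_i$, we get $m(A')<m(A)$, which is impossible.

So the $z_i$, together with a free generating set of $H_Y$, are linearly independent in $Q(H)$. By lemma \ref{basic},
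$H_{Y'}=H_Y*K\langle z_1,\ldots,z_m\rangle$, and $(z_i)$ is a triangular system over $H_Y$. \end{proof}

\begin{theo}\label{main}
Let $H=K\langle X\rangle$ be a connected Hopf algebra. Then $H$ is triangular. More generally, $K\langle Y\rangle$ is a factor of $H$
for each closed subset $Y$ of $X$.
\end{theo}

\begin{proof} The coproduct of a letter involves finitely many letters, so each letter belongs to a countable closed set. Unions of closed sets are closed.
So there is a well-ordered chain of closed sets from $Y$ to $X$, with unions at limit ordinals, whose successive differences are countable.
We refine it by adding the elements of each difference one at a time, following a finite sequence or a sequence indexed by $\mathbb{N}$.

The map $V\mapsto H_V$ commutes with increasing unions, since each element of $H_V$ lies in a finite-dimensional subcoalgebra of $K\langle V\rangle$.
If $V$ is closed, $H_V$ is free. By repeated use of lemma \ref{step}, each $H_V$ of the refined chain is a factor of the next one.
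Concatenating the triangular systems, we obtain a triangular system of $H$ over $K\langle Y\rangle$. \end{proof}

{\bf Remark.} Conversely, any well-ordered sequence of extensions $A\subseteq A[c]$ starting from $K$ gives a free, connected Hopf algebra.
So this construction yields all the connected coproducts on free algebras, up to isomorphism.

\subsection{Primitive elements and coideal subalgebras}

\begin{cor}\label{lie}
Let $H$ be a free, connected Hopf algebra.
\begin{enumerate}
\item The Lie algebra $\g$ of its primitive elements is free. In particular, a Lie algebra whose enveloping algebra is free is a free Lie algebra.
\item Each left or right coideal subalgebra of $H$ is a free algebra.
\end{enumerate}
\end{cor}

\begin{proof} By theorem \ref{main}, we can filter $H$ as in lemma \ref{weights}.

1. The primitive elements of $\gr H$ form a free Lie algebra, and $\gr\g$ is a graded Lie subalgebra of it.
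By the Shirshov-Witt theorem \cite{Shirshov,Witt}, $\gr\g$ is free. As it lies in positive degrees, it has homogeneous free generators,
and their lifts freely generate $\g$. For the last assertion, $\U(L)$ is connected and its Lie algebra of primitive elements is $L$.

2. If $A$ is a one-sided coideal subalgebra of $H$, then $\gr A$ is a graded one-sided coideal subalgebra of the free, positively graded Hopf algebra $\gr H$.
It is free by \cite[Theorem A]{YZ}, and we lift homogeneous free generators as before. \end{proof}

{\bf Remark.} The first point fails in characteristic $p>2$. The Lie algebra $L$ with generators $x,y,z$ and relation $x+[y,z]+ad(x)^p(z)=0$
is not free \cite{ZMU}, whereas $\U(L)$ is freely generated by $y+x^p$ and $z$. As these two elements are primitive, this example does not
exclude an extension of theorem \ref{main}. Our proof of that theorem needs characteristic zero in the first point of proposition \ref{val}.

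\section{The Malvenuto-Reutenauer Hopf algebra}

\subsection{A characterization}

\begin{defi}\textnormal{
A Hopf algebra is {\it ample} if it has countable dimension, is cofree, and is freely generated by a set containing infinitely many primitive elements.
}\end{defi}

\begin{lemma}\label{MRample}
$\FQSym$ is ample.
\end{lemma}

\begin{proof} It is positively graded, free and cofree \cite{AS,PR}. Its basis $(F_\sigma)$ is indexed by the permutations, and its product is the
shifted shuffle. Let $e_n$ be the basis element of the identity of $\mathfrak{S}_n$. Then $\Delta(e_n)=\sum_i e_i\otimes e_{n-i}$,
so the component $q_n$ of degree $n\geq 1$ of $\log(\sum_k e_k)$ is primitive.

The linear form $\zeta$ equal to $1$ on the $e_n$ and to $0$ on the other $F_\sigma$ is a character, and $\zeta(q_n)=1/n$.
Its convolution logarithm vanishes on $\FQSym^{+2}$ and agrees with $\zeta$ on primitive elements. So $q_n\notin\FQSym^{+2}$.
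Hence the $q_n$ belong to a homogeneous basis of a graded complement of $\FQSym^{+2}$ in $\FQSym^+$. Such a basis generates $\FQSym$,
and does so freely by lemma \ref{basic}. \end{proof}

Let $H$ be ample. A set of primitive letters is closed. So, by theorem \ref{main}, $H$ has a triangular system $Z$ over $K$ which contains
infinitely many primitive elements. We fix such a system. By transfinite induction, each element of $Z$ belongs to a finite closed subset of $Z$.
If $Z'\subseteq Z''$ are closed subsets of $Z$, then $Z''\setminus Z'$ is a triangular system of $K\langle Z''\rangle$ over $K\langle Z'\rangle$.
A Hopf subalgebra of $H$ will be called {\it admissible} if it is a factor of $K\langle Z'\rangle$ for some finite closed $Z'\subseteq Z$.
This then holds for all the larger finite closed subsets.

\begin{lemma}\label{forth}
Let $A$ be an admissible Hopf subalgebra of an ample Hopf algebra $H$, and let $c$ be a cocycle of $A$. The inclusion of $A$ extends to an injective
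Hopf algebra morphism $A[c]\longrightarrow H$, with admissible image.
\end{lemma}

\begin{proof} By lemma \ref{cofree}, $c=\tdelta(w)$ for some $w\in H^+$. Take a finite closed $Z'$ such that $w\in K\langle Z'\rangle$ and such that
$K\langle Z'\rangle$ has a triangular system $z_1,\ldots,z_m$ over $A$. Choose a primitive $u\in Z\setminus Z'$, and put $z=u+w$.
Then $\tdelta(z)=c$, the set $Z'\cup\{u\}$ is closed, and:
$$K\langle Z'\cup\{u\}\rangle=K\langle Z'\rangle*K[z]=(A*K[z])*K\langle z_1,\ldots,z_m\rangle.$$
So $A*K[z]$ is a copy of $A[c]$, and $z_1,\ldots,z_m$ is a triangular system over it. \end{proof}

\begin{theo}\label{unique}
A Hopf algebra is isomorphic to $\FQSym$ if, and only if, it is ample.
\end{theo}

\begin{proof} By lemma \ref{MRample}, it is enough to show that two ample Hopf algebras $H$ and $H'$ are isomorphic.
Let $f:A\longrightarrow A'$ be an isomorphism between admissible Hopf subalgebras of $H$ and $H'$, and let $h\in H$.
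There is a finite closed $Z'$ such that $K\langle Z'\rangle$ contains $h$ and has $A$ as a factor. So $K\langle Z'\rangle$ is obtained from $A$
by finitely many extensions by cocycles. By lemma \ref{forth} in $H'$, $f$ extends to an isomorphism from $K\langle Z'\rangle$
to an admissible Hopf subalgebra of $H'$. In the same way, $f$ can be extended so that its image contains a given element of $H'$.

We start with $A=A'=K$, and apply these two operations alternately to the elements of countable bases of $H$ and $H'$.
The union of the resulting maps is an isomorphism from $H$ to $H'$. \end{proof}

\subsection{Hopf subalgebras, quotients and retracts}

\begin{lemma}\label{hull}
Each free, connected Hopf algebra $H$ of countable dimension is isomorphic to a factor of $\FQSym$.
\end{lemma}

\begin{proof} Let $H^{(0)}=H*K\langle u_1,u_2,\ldots\rangle$, where the $u_n$ are primitive. Given $H^{(k)}$, choose a basis of its space of cocycles.
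We define $H^{(k+1)}$ by freely adjoining, for each $c$ in this basis, a generator $z_c$ with $\tdelta(z_c)=c$.
The union of the $H^{(k)}$ is connected, has countable dimension, and is cofree by lemma \ref{cofree}.
It is freely generated by a set containing the $u_n$, and $H$ is a factor of it. By theorem \ref{unique}, it is isomorphic to $\FQSym$. \end{proof}

\begin{theo}\label{sub}
Let $H$ be a connected Hopf algebra of countable dimension.
\begin{enumerate}
\item $H$ is free if, and only if, it is isomorphic to a Hopf subalgebra of $\FQSym$.
\item $H$ is cofree if, and only if, it is isomorphic to a quotient Hopf algebra of $\FQSym$.
\item $H$ is free and cofree if, and only if, there are Hopf algebra morphisms $H\longrightarrow\FQSym\longrightarrow H$ whose composition is $\Id_H$.
\end{enumerate}
\end{theo}

\begin{proof} $\Longleftarrow$. By \cite[Theorems A and B]{YZ}, each Hopf subalgebra of a free, positively graded Hopf algebra is free, and each quotient
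of a cofree, positively graded Hopf algebra is cofree, whether homogeneous or not.

$\Longrightarrow$. The first point comes from lemma \ref{hull}. For the third point, $H$ is a factor of $\FQSym$, and $\Id_H$ extends to
$\FQSym$ by lemma \ref{extend}. For the second point, let $T$ be the tensor algebra on the space $H^+$. Give it the coproduct which extends that of
$H=K\oplus H^+\subseteq T$. Then $T$ is a free, connected Hopf algebra of countable dimension, and the product of $H$ defines a surjective
Hopf algebra morphism $T\longrightarrow H$. By lemmas \ref{hull} and \ref{extend}, this morphism extends to $\FQSym$. \end{proof}

{\bf Remarks.}
\begin{enumerate}
\item The surjection $T\longrightarrow H$ exists without the cofreeness of $H$. So the connected Hopf algebras of countable dimension are exactly
the quotients of the Hopf subalgebras of $\FQSym$.
\item The condition on primitive generators cannot be removed from theorem \ref{unique}, as the polynomial algebra on one primitive element shows.
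We do not know whether each retract of $\FQSym$ can be positively graded.
\end{enumerate}

\end{document}
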